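\documentclass[12pt,reqno]{amsart}
\usepackage{mathtools,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\kk}{\mathsf k}

\begin{document}

\title[The arctic curve of a non-integrable model]{The Airy line ensemble at the arctic curve\\ of a non-integrable model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study uniform graph homomorphisms from a square of side $n$ to a $d$-regular tree, with domain wall boundary values. We prove that the boundary of a frozen corner has Tracy--Widom fluctuations of size $n^{1/3+o(1)}$ at all but $o(n)$ of its points in the interior of the square, and that the level lines behind it converge to the Airy line ensemble. The same holds for a general class of monotone path ensembles with short-range repulsion, without any smallness assumption. The main step is a Harnack inequality for the curvature of the arctic curve, which holds down to the scale of the fluctuations.
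\end{abstract}

\maketitle

\section{Introduction}

A variational principle describes the limit shape of a random surface. Steep boundary values usually force the limit shape to have frozen regions, which are separated from the disordered region by an arctic curve. The fluctuations of this curve are expected to be universal. They should have size $n^{1/3}$ over distances $n^{2/3}$, and should be governed by the Airy line ensemble \cite{PS,CH}, whatever the short-range repulsion between the level lines is. This prediction was formulated for crystal facets by Ferrari, Pr\"ahofer and Spohn \cite{FPS}.

The prediction has been confirmed in integrable models. Examples are the Aztec diamond \cite{Joh}, the crystal corner \cite{FS} and lozenge tilings of polygons \cite{AH1}. For alternating sign matrices, Ayyer, Chhita and Johansson \cite{ACJ} found the fluctuations of the maximum of the top path, and Liao \cite{Liao} recently proved convergence to the Airy line ensemble. All these proofs use exact formulas for a lattice model.

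Menz and Tassy \cite{MT} proposed graph homomorphisms to a $d$-regular tree as a test case for the theory beyond integrability. They proved a variational principle and asked about the arctic curve of such a model. Lammers and Tassy \cite{LT} then showed that the model is monotone and that its surface tension is strictly convex. For $d=2$ and domain wall boundary values the model is that of alternating sign matrices, whose arctic curve was established by Aggarwal \cite{Agg} through the tangent method of Colomo and Sportiello \cite{CS}. For $d\ge3$ no formula for the surface tension or the arctic curve is known.

In this article we prove convergence to the Airy line ensemble along the arctic curve for every $d$ (Theorem~\ref{t_tree}). This is a special case of a universality theorem (Theorem~\ref{t_main}) which uses only monotonicity and short-range repulsion. To our knowledge, it is the first such result for a dense lattice model that is not integrable. The price for having no formulas is that the centering and the scale are not explicit, that the exponents are obtained up to $o(1)$, and that $o(n)$ points of the curve are excluded.

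Let us describe the argument. Like Liao, we identify the limit by the theorem of Aggarwal and Huang \cite{AH2}: an ensemble of non-intersecting Brownian lines whose top line is asymptotically a parabola is the Airy line ensemble, up to an affine shift. The difficulty is to produce the parabola. The expected position of the top level line is essentially concave, so its curvature is a measure $\nu$. A priori this measure could be singular on all scales between $1$ and $n$, and a limit shape theorem says nothing about these scales.

We show that the density of $\nu$ on a small interval is at least a fixed multiple of its density on a much larger one. For this we compare the top lines with a thin bundle of Brownian bridges, whose outline is an ellipse. If the arctic curve were flatter than the ellipse, the difference of the two surfaces would have the sign pattern $+,-,+$ along the edge. Planarity and the maximum principle forbid this. The idea of following nodal domains to the boundary is classical for planar elliptic equations; see \cite{DS} for planar arguments in the regularity theory of limit shapes. We use it twice. On large scales we apply it to a limiting equation, and this gives the exponent $1/3$. On the scale of the fluctuations we apply it to the random lines themselves, by means of Sheffield's cluster swapping \cite{She}. The ergodic theorem then yields the parabola at a typical point.

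\subsection*{Overview over the article}
Section~\ref{s_main} states the results. Section~\ref{s_walls} contains the monotonicity and concentration estimates, and the facts that are specific to trees. Section~\ref{s_dilute} derives a comparison principle for dilute bundles of level lines. Section~\ref{s_doubling} shows that $\nu$ is doubling and deduces tightness. The Harnack inequalities are in Section~\ref{s_harnack}, and Section~\ref{s_proof} completes the proof.

\subsection*{Notation}
\begin{itemize}
\item $C$ and $c$ are positive constants. They may depend on the model and on the parameter $\delta$ below, but not on $n$.
\item $|I|$ is the length of an interval $I$. We omit roundings of times and heights.
\item $\T$ is the $d$-regular tree with root $\mathbf r$, and $\mathbf g$ is a geodesic ray starting at $\mathbf r$.
\item $(\mathcal A_j)_{j\ge1}$ is the stationary Airy line ensemble, and $\cS_j(u)=2^{-1/2}(\mathcal A_j(u)-u^2)$.
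\end{itemize}

\section{Edge universality for graph homomorphisms}\label{s_main}

Let $d\ge2$. We choose $h$ uniformly among the graph homomorphisms $\{0,\dots,n\}^2\to\T$ which satisfy $h(x)=\mathbf g(|x_1-x_2|)$ on the boundary of the square. Set
\[
\varphi(x)=d_\T(h(x),\mathbf r),\qquad G(x)=\tfrac12\bigl(x_1+x_2-\varphi(x)\bigr).
\]
The function $G$ increases by $0$ or $1$ in each coordinate direction. The set $\{G=0\}$, where $h$ moves away from the root at maximal speed, is the \emph{frozen corner} at the origin. For $1\le j\le n$, the $j$-th \emph{wall} is the dual path that separates $\{G<j\}$ from $\{G\ge j\}$. In the coordinates $(t,y)=(x_1-x_2,\,n-x_1-x_2)$ it is the graph of a function $\gamma_j$ with steps $\pm1$. We continue it outside the square by straight rays, so that
\begin{equation}\label{e_bc}
\gamma_j(t)=n+1-2j-|t|\qquad\text{for }|t|\ge n-\beta j,
\end{equation}
with $\beta=1$. The wall $\gamma_1$ is the discrete arctic curve.

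We now isolate the properties of the walls that we need. A \emph{path} is a function on $[-n,n]\cap\Z$ with steps $\pm1$ and with the parity of $n+1+t$, extended by linear interpolation. Let $v(\gamma)$ be the number of its interior local minima, which we call \emph{valleys}.

\begin{definition}[Wall ensemble]\label{d_wall}
Fix $q\ge1$, $r_0\ge2$, $\alpha\in(0,1]$ and $\beta\in\{0,1\}$. For every $n$ let $W\ge0$ be a function of finite ordered families of paths $\gamma_1\ge\dots\ge\gamma_k$, with $W(\emptyset)=1$, such that:
\begin{enumerate}
\item[(W1)] $W$ is unchanged if all paths are raised by $2$.
\item[(W2)] $W(\gamma)W(\gamma')\le W(\gamma\vee\gamma')W(\gamma\wedge\gamma')$ for families of the same size.
\item[(W3)] If $\xi$ is the top or the bottom path of $\gamma$, then $W(\gamma)\le q^{v(\xi)}W(\gamma\setminus\xi)$. Equality holds if $\xi$ stays at distance at least $r_0$ from the other paths.
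\end{enumerate}
The \emph{wall ensemble} is the probability measure proportional to $W$ on the families of $N=\lfloor\alpha n\rfloor$ paths that satisfy \eqref{e_bc}. We assume that their total weight is positive.
\end{definition}

One example is
\[
W(\gamma)=\exp\Bigl(-\sum_{j,t}U\bigl(\gamma_j(t)-\gamma_{j+1}(t)\bigr)\Bigr),\qquad q=1,\quad\beta=0,
\]
where $U\ge0$ is convex, $U(0)=\infty$, $U(2)<\infty$, and $U=0$ on $[r_0,\infty)$. This describes lozenge tilings of a hexagon with an arbitrarily strong convex repulsion between the paths. Our main example is the following.

\begin{lemma}\label{l_tree}
The walls of $h$ form a wall ensemble with $q=d-1$, $r_0=2$ and $\alpha=\beta=1$.
\end{lemma}

Let $m$ be the least concave majorant of $t\mapsto\E\gamma_1(t)$ on $[1-n,n-1]$, and let $m'$ be its right derivative. We will see that $m-2\le\E\gamma_1\le m$. For $\delta>0$ let $\mathcal I_n(\delta)$ be the closure of
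\[
\{t:\ |t|\le(1-\delta)n,\ |m'(t)|\le1-\delta\}.
\]
This is an interval. In the tree model, concavity shows that it contains every point of the curve $m$ at distance at least $2\delta n$ from the sides of the square. Finally, set
\[
\sigma(a)^2=(1-a^2)\sqrt{\bigl(1+(q-1)a^2\bigr)/q}.
\]

\begin{theorem}[Edge universality]\label{t_main}
Consider a wall ensemble and let $\delta>0$. There are sets $\mathcal G_n\subset\mathcal I_n(\delta)\cap\Z$, which contain all but $o(n)$ of the integers of $\mathcal I_n(\delta)$, with the following property. For every sequence $t_n\in\mathcal G_n$ there are deterministic numbers $b_n$, $a_n=m'(t_n)+o(1)$ and $T_n=n^{2/3+o(1)}$ such that
\[
\left(\frac{\gamma_j(t_n+uT_n)-b_n-a_nuT_n}{\sigma(a_n)\sqrt{T_n}}\right)_{j\ge1,\ u\in\R}\longrightarrow\ \bigl(\cS_j(u)\bigr)_{j\ge1,\ u\in\R}
\]
in law, uniformly on compact sets.
\end{theorem}

\begin{theorem}[Tree-valued homomorphisms]\label{t_tree}
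For every $d\ge2$, Theorem~\ref{t_main} applies to the walls of $h$. Moreover there is $c>0$ such that $[-cn,cn]\subset\mathcal I_n(c)$ for large $n$. In particular, for $t_n\in\mathcal G_n$ the position $\gamma_1(t_n)$ of the arctic curve fluctuates on the scale $n^{1/3+o(1)}$ according to the GUE Tracy--Widom law.
\end{theorem}

For $d=2$ the result of \cite{Liao} is more precise, as it covers every interior point. The new cases are $d\ge3$.

We will use the following characterization. A strictly ordered family $(L_j)_{j\ge1}$ of random continuous functions on $\R$ has the \emph{Brownian Gibbs property} if finitely many consecutive lines on a compact interval, conditioned on everything else, are standard Brownian bridges conditioned to keep the order.

\begin{theorem}[Aggarwal and Huang \cite{AH2}]\label{t_AH}
Let $L$ have the Brownian Gibbs property. Suppose that for every $\varepsilon>0$ there is $C_\varepsilon$ such that
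\[
\P\bigl(|L_1(u)+2^{-1/2}u^2|\le\varepsilon u^2+C_\varepsilon\bigr)\ge1-\varepsilon\qquad\text{for all }u\in\R.
\]
Then $L$ has the law of $(\cS_j(u)+\mathfrak l u+\mathfrak c)_{j,u}$, where the random pair $(\mathfrak l,\mathfrak c)$ is independent of $\cS$.
\end{theorem}

\section{Monotonicity and concentration}\label{s_walls}

We use the four functions theorem of Ahlswede and Daykin \cite{AD} in the following form. By (W2), any two sets $E,F$ of families of the same size satisfy
\begin{equation}\label{e_AD}
W(E)\,W(F)\le W(E\vee F)\,W(E\wedge F).
\end{equation}
In particular, if we prescribe the values $\gamma_j(t)$ on some set of pairs $(j,t)$, then the conditional law is stochastically increasing in these values. We call this \emph{monotonicity}. By (W3), moving the top or bottom path far away is the same as deleting it.

\subsection{The walls of a tree-valued homomorphism}

\begin{proof}[Proof of Lemma~\ref{l_tree}]
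The reduction to $\varphi$ and its monotonicity are due to \cite{LT}. We have $\varphi\ge|x_1-x_2|$, so every component of $\{\varphi\ge1\}$ touches the boundary. On a component of $\{\varphi\ge k\}$, the ancestor of $h(x)$ at distance $k$ from the root is constant. It equals $\mathbf g(k)$ if the component touches the boundary. Otherwise it can be any of the $q=d-1$ children of the previous ancestor. Hence $\varphi$ has weight $q^{c(\varphi)}$, where $c(\varphi)$ is the total number of components of the sets $\{\varphi\ge k\}$ that avoid the boundary.

For an arbitrary ordered family $\gamma$, continue each path by a ray of slope $+1$ on the left and a ray of slope $-1$ on the right. Put $W(\gamma)=0$ if two paths share an edge. Otherwise let $G(x)$ be the number of paths above the site $x\in\Z^2$, and let $\varphi=x_1+x_2-2G$. Let $c(\varphi)$ count the finite components of the sets $\{\varphi\ge k\}$, and put $W(\gamma)=q^{c(\varphi)}$. Under \eqref{e_bc} this is the weight found above. Property (W1) is clear.

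We check (W2). By parity, no edge joins $\{\varphi\ge k>\varphi'\}$ to $\{\varphi'\ge k>\varphi\}$. So the graphs induced on $\{\varphi\vee\varphi'\ge k\}$ and $\{\varphi\wedge\varphi'\ge k\}$ are the union and the intersection of the graphs for $\varphi$ and $\varphi'$. Contract the complement of a large box to one vertex. The number of components is the number of vertices minus the rank of the edge set, and the rank is submodular. This gives (W2).

For (W3), order the sites lexicographically by $(x_1+x_2,x_1)$. If $x$ is the largest site of a finite component, then $\varphi(x+e_1)=\varphi(x+e_2)=\varphi(x)-1$, and so $x+(\frac12,\frac12)$ is a valley of wall $G(x)+1$. Thus $c(\varphi)$ is the number of \emph{good} valleys, meaning those for which no path in $\{\varphi\ge\varphi(x)\}$ leads from $x$ to a larger site.

A site $z$ beyond wall $G(x)+1$ with $z_1+z_2\le x_1+x_2+1$ has $\varphi(z)<\varphi(x)$. Hence goodness does not depend on the lower walls. If a wall does not touch the wall above it, then all its valleys are good, since the corresponding sites are local maxima of $\varphi$. This proves (W3) for the bottom path.

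Deleting the top wall lowers $\varphi$ by $2$ on $\{G=0\}$, up to a global constant. This preserves goodness, which gives the inequality in (W3). Suppose that $\gamma_1>\gamma_2$, and consider a path which shows that a valley of a lower wall is not good. Translate its portions in $\{G=0\}$ by $(1,1)$. The translated sites have $G\le1$, so after the deletion their heights are at least those of the original sites. They are still joined to the rest of the path. Hence the valley remains not good, and equality holds.
\end{proof}

\begin{lemma}\label{l_corner}
In the tree model $m(0)\le(1-c)n$ for large $n$. Consequently $[-cn,cn]\subset\mathcal I_n(c)$, after decreasing $c$.
\end{lemma}

\begin{proof}
Let $Z_n$ be the partition function. Take height functions on $[0,n]^2$ and on $[1,n+1]^2$, and extend them by $|x_1-x_2|$. Their maximum is admissible for $[0,n+1]^2$ and their minimum for $[1,n]^2$. The four functions theorem gives $Z_n^2\le Z_{n+1}Z_{n-1}$. A height function with a macroscopic flat part shows that $Z_n\ge e^{cn^2}$. Hence $Z_n/Z_{n-1}\ge e^{cn}$.

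The paths with $\gamma_1(0)\ge(1-\eta)n$ have only $O(\eta n)$ steps against the prevailing direction in each half. For small $\eta$, the sum of $q^{v(\gamma_1)}$ over them is at most $e^{cn/2}$. By (W3), their probability is at most $e^{cn/2}Z_{n-1}/Z_n\to0$. Together with \eqref{e_mean} below this gives the first claim. The second follows because $m$ is even and concave.
\end{proof}

\subsection{General estimates}
From now on we consider an arbitrary wall ensemble. The first estimate is the martingale argument of \cite{CEP,MT}, applied along a wall.

\begin{lemma}[Concentration]\label{l_conc}
For any prescribed values, and for all $j$ and $t<t'$, the increment $\Delta=\gamma_j(t')-\gamma_j(t)$ satisfies
\[
\P(|\Delta-\E\Delta|\ge\lambda)\le2\exp\bigl(-\lambda^2/8(t'-t)\bigr).
\]
\end{lemma}

\begin{proof}
By (W1) we may fix $\gamma_j(t)$, and let the prescribed values move by a common even constant. These configurations form a lattice. Reveal the steps of $\gamma_j$ from $t$ to $t'$. The two possible outcomes of a step give revealed paths $\pi\le\pi'\le\pi+2$. By monotonicity and (W1), the two conditional means of $\gamma_j(t')$ differ by at most $2$. Now apply the Azuma--Hoeffding inequality.
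\end{proof}

By chaining, the oscillation of $\gamma_j-\E\gamma_j$ on an interval $I$ is then sub-Gaussian on the scale $\sqrt{|I|}$.

A \emph{free bridge} is a single path with weight $q^{v}$ which is prescribed outside an interval. Its mean is within $2$ of its chord. Indeed, if the valleys are counted cyclically, the mean equals the chord. By the FKG inequality this cyclic law lies between the laws with the lowest and the highest choice of the two adjacent outside values, and these choices differ by $2$.

Given everything else, $\gamma_1$ dominates a free bridge on any subinterval of $[1-n,n-1]$, as we see by moving the other walls down. Therefore
\begin{equation}\label{e_mean}
m-2\le\E\gamma_1\le m .
\end{equation}

With an exponential tilt $\lambda$, the steps of a single path form a two-state Markov chain. Its transfer matrix has leading eigenvalue $\cosh\lambda+(\sinh^2\lambda+q)^{1/2}$. When the mean slope is $a$, the asymptotic variance is $\sigma(a)^2$. We use the local limit theorem and the invariance principle for this chain, which are uniform when $a$ stays away from $\pm1$.

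\begin{lemma}[Index shift]\label{l_shift}
Conditionally on $\gamma_1$, the wall $\gamma_{j+1}$ is stochastically dominated by the unconditioned wall $\gamma_j$.
\end{lemma}

\begin{proof}
Deleting $\gamma_1$ raises the other walls. Add a new bottom path far below them, and renumber the walls from $1$ to $N$. Wherever \eqref{e_bc} prescribes $\gamma_{j+1}$, the original wall $\gamma_j$ lies above the prescribed value. Hence \eqref{e_AD} shows that the new family is dominated by the original one.
\end{proof}

\section{Dilute bundles of walls}\label{s_dilute}

A \emph{window} consists of a time interval $J$ and of the top $K$ walls, none of which is prescribed by \eqref{e_bc} in the interior of $J$. In this section we condition on everything outside a window. All estimates are uniform in these data. They also apply if the left end of $J$ is the first time in some range at which a wall exceeds a given line, and the right end is a last such time, because these times are determined by the outside data. All lines in this section have slope at most $1-\delta/2$ in absolute value.

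\begin{lemma}\label{l_updown}
Let $\ell$ be a line, $x\le|J|$ and $\lambda\ge1$. Each of the following holds with probability at least $1-Ce^{-c\lambda^2}$, simultaneously at all times of $J$ within distance $x$ of an endpoint.
\begin{enumerate}
\item[(i)] If $\gamma_1\le\ell$ at both ends of $J$ and $\gamma_{K+1}\le\ell$ on $J$, then $\gamma_1\le\ell+\lambda\sqrt{Kx}$.
\item[(ii)] If $\gamma_K\ge\ell$ at both ends of $J$, then $\gamma_K\ge\ell-\lambda\sqrt{Kx}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (i). Statement (ii) is its mirror image, after the walls below $\gamma_K$ have been deleted.

First let $x=|J|$. We may assume that $s=\sqrt{x/K}$ is large, since otherwise the Lipschitz property suffices. Raise the endpoints of wall $j$ to $\ell+(K+1-j)s$, and continue it outside $J$ upwards at maximal slope. By (W3), the new law has a density with respect to $K$ independent free bridges, and this density is maximal when all gaps are at least $r_0$. A free bridge stays within $s/4$ of its chord with probability at least $e^{-Cx/s^2}$. So the density is at most $e^{CK^2}$.

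By Lemma~\ref{l_conc}, the top $\lceil K/2\rceil$ bridges all exceed their chords by $\lambda\sqrt{Kx}$ with probability at most $(Ce^{-c\lambda^2K})^{K/2}$. Hence, for large $\lambda$, we have $\gamma_{\lceil K/2\rceil}\le\ell+2\lambda\sqrt{Kx}$ on $J$, except with probability $e^{-c\lambda^2K^2}$. Repeat the argument for the walls above this one. At the stage where $K_i\le2^{-i}K$ walls remain, use $\lambda(K/K_i)^{1/4}$ in place of $\lambda$. The displacements sum to at most $C\lambda\sqrt{Kx}$ and the error probabilities to at most $Ce^{-c\lambda^2}$.

For general $x$ we may assume $x\ge\lambda^2K/4$, again by the Lipschitz property. Apply the case just proved to the intervals of length $x_i=2^{-i}|J|\ge x$ that start at an endpoint of $J$, with $\lambda_i=c\lambda(x_i/x)^{1/4}$. At each stage, rotate the line about this endpoint so that it lies above the previous bound at the new far end. The total change of slope is at most
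\[
C\sum_i\lambda_i\sqrt{K/x_i}\le Cc\lambda\sqrt{K/x}.
\]
For small $c$ this keeps the slopes away from $\pm1$ and gives the claim.
\end{proof}

Now take sequences with $K\to\infty$ and $s=\sqrt{T/K}\to\infty$, times $t_0$, and lines $\ell$ of slope $a$. Define the profile
\begin{equation}\label{e_profile}
X_n(\kappa,u)=\frac{(\gamma_j-\ell)(t_0+uT)}{\sigma(a)\sqrt{KT}},\qquad j=\max(1,\lceil\kappa K\rceil).
\end{equation}
We draw $\kappa=0$ at the top. For a $C^2$ function $w(\kappa,u)$ with $w_\kappa<0$, put
\[
\mathcal E(w)=\iint\Bigl(\frac{w_u^2}2+\frac{\pi^2}{6w_\kappa^2}\Bigr),\qquad p=\frac{\pi^2}{3|w_\kappa|^3},\qquad \cN[w]=-w_{uu}-p_\kappa .
\]
Here $\mathcal E$ is the action of non-intersecting Brownian motions \cite{Mat,GZ}, and $\cN$ is its first variation.

\begin{lemma}[Comparison principle]\label{l_comp}
Let $w$ be as above on $D=[0,\kappa_1]\times[u_-,u_+]$, where $D$ corresponds to a window. Let $F$ be the union of the two sides and the bottom of $D$. Let $D_0\subset D$ be a rectangle with nonempty interior, and let $\varepsilon>0$. Then the probabilities of the following two events tend to zero.
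\begin{enumerate}
\item[(a)] $X_n\ge w+\varepsilon$ on $F\cup\{\cN[w]\ge0\}$, and $X_n\le w-\varepsilon$ on $D_0$.
\item[(b)] $X_n\le w-\varepsilon$ on $F\cup\{\kappa=0\}\cup\{\cN[w]\le0\}$, and $X_n\ge w+\varepsilon$ on $D_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be the law of $\lceil\kappa_1K\rceil$ independent paths of mean slope $a$, started at the positions given by $w(\cdot,u_-)$. Subtract $\ell$, and measure time in units of $s^2$ and height in units of $\sigma(a)s$. In these units the paths converge to standard Brownian motions, the window has length of order $K$, and $w$ describes particles with drift $w_u$ and spacing $V_w=-w_\kappa$. By the Karlin--McGregor formula \cite{KM}, the principal eigenvalue for $r$ ordered Brownian motions in a strip of width $Vr$ is
\begin{equation}\label{e_KM}
\sum_{i=1}^r\frac{\pi^2i^2}{2V^2r^2}=\frac{\pi^2r}{6V^2}\bigl(1+O(1/r)\bigr).
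\end{equation}

\emph{Step 1: a lower bound.} Divide the paths into groups of $r$. Confine each group to the tube that $w$ assigns to it, and require all gaps to be at least $r_0$. Cut time into long blocks of fixed length. At the end of each block, require each particle to lie within $V_w/4$ of its place in the equally spaced configuration in the interior of the tube. On a block the tube is asymptotically straight. By the invariance principle, \eqref{e_KM} and the Cameron--Martin formula, the cost per particle and unit of time is $w_u^2/2+\pi^2/6V_w^2$, up to an error that is small when $r$ and then the block length are large. We obtain a set $\mathcal H$ of families with gaps at least $r_0$, and with profiles uniformly $o(1)$-close to $w$, such that
\begin{equation}\label{e_lower}
Q(\mathcal H)\ge\exp\bigl(-K^2(\mathcal E(w)+o(1))\bigr).
\end{equation}

\emph{Step 2: an upper bound.} Consider $r$ Brownian motions that start in an interval of length $Vr$, and run them for time $\zeta r$. Given $\eta>0$, the probability that $\eta r$ of them move by more than $\eta r$ is at most $C^re^{-\eta^3r^2/2\zeta}$. Otherwise $(1-\eta)r$ of them stay in a strip of width $(V+2\eta)r$. The probability that they do so and remain ordered is at most
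\[
e^{O(r\log r)}\exp\Bigl(-\zeta r^2\,\frac{\pi^2(1-\eta)^3}{6(V+2\eta)^2}\Bigr).
\]
To see this, bound the $L^2$ norm of their density at time $1$ and apply \eqref{e_KM}. Choose $\eta$ small, then $\zeta$ small, then $r$ large. By convexity of $V^{-2}$, the probability that all $r$ motions stay ordered is at most
\begin{equation}\label{e_cell}
\exp\Bigl(-\zeta r^2\Bigl[\frac{\pi^2}{6V_w^2}-p\,(V-V_w)-\eta'\Bigr]\Bigr),
\end{equation}
with $\eta'$ as small as we wish. The bound is trivial for large $V$. By the invariance principle it therefore holds for our paths, for all initial positions, and also when they are given a common bounded drift.

Divide the window into cells of $r$ paths and duration $\zeta r$. In each cell change the drift to $w_u$, and use \eqref{e_cell} with the initial width of the group. By the Markov property we obtain
\[
Q\bigl[\mathbf 1_{\mathrm{ordered}}\,e^{K^2\Phi}\bigr]\le e^{(C\eta'+o(1))K^2}.
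\]
Here, if $Y$ denotes the profile of the paths, $\Phi$ is a Riemann sum for
\[
\iint\Bigl(w_uY_u-\frac{w_u^2}2+\frac{\pi^2}{6V_w^2}+p\,(Y_\kappa-w_\kappa)\Bigr).
\]
We have used that the width of a group is at most the distance from its first path to the first path of the next group. If $Y$ is bounded and $Y=w+o(1)$ on $F$, summation by parts turns $\Phi$ into a Riemann sum for
\begin{equation}\label{e_first}
\mathcal E(w)+\iint(Y-w)\cN[w]-\int p\,(Y-w)\big|_{\kappa=0}\,du ,
\end{equation}
up to $o(1)$.

\emph{Step 3: conclusion.} Let $E$ be the event in (b). Extend each $\xi\in\mathcal H$ outside the window upwards at maximal slope, and complete it by the given lower walls. For $\gamma\in E$, the family $\gamma\wedge\xi$ has the outside data of $\gamma$, and $\gamma\vee\xi$ has those of $\xi$. By (W3), the weight of $\xi$ is the product of the free weights of its top paths and the weight of the lower walls. The weight of $\gamma\vee\xi$ is at most the corresponding product. For fixed endpoints, the free weights are proportional to $Q$ up to a factor $C^K$. Apply \eqref{e_AD} for each choice of the right endpoints of $\xi$, and sum over these choices. This gives
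\[
\P(E)\,Q(\mathcal H)\le C^K\,Q(E\vee\mathcal H).
\]
The profiles $Y$ in $E\vee\mathcal H$ are bounded. They satisfy $Y\ge w-o(1)$ everywhere, $Y\ge w+\varepsilon$ on $D_0$, and $Y=w+o(1)$ on $F\cup\{\kappa=0\}\cup\{\cN[w]\le0\}$. By \eqref{e_first} they have $\Phi\ge\mathcal E(w)+c$, with $c>0$ independent of $\eta'$. Together with \eqref{e_lower} this yields $\P(E)\le e^{-cK^2/2}$ for large $n$.

For (a), extend $\xi$ downwards, move its lower walls far down, and use $E\wedge\mathcal H$. Now $Y\le w+o(1)$, so the last term of \eqref{e_first} has the favorable sign.
\end{proof}

We need explicit barriers. Let $e(u)=\sqrt{1-u^2}$. For small $\eta>0$ put $f(y)=1-y^2+\eta(y+1)$ on $[-1+\eta,1]$, and continue $f$ as a $C^1$ function by a decaying exponential on $[1,\infty)$. Then $f>0$ and $f'(y)>-2y$. Let $\kappa_*=\pi^{-1}\int\sqrt f$, which is close to $1/2$. Define $y(\kappa)$ for $0<\kappa\le\kappa_*$ by $\pi^{-1}\int_{y(\kappa)}^\infty\sqrt f=\kappa$, and set
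\[
w^+(\kappa,u)=y(\kappa)e(u),\qquad w^-(\kappa,u)=-y(\kappa_*-\kappa)e(u).
\]
Since $e''=-e^{-3}$, a computation gives $\cN[w^+]=(2y+f'(y))/2e^3$. Thus, for $|u|<1$,
\begin{equation}\label{e_barriers}
\cN[w^-]<0<\cN[w^+],\qquad w^-\le w^+,\qquad w^-\le e,\qquad w^+\ge-e .
\end{equation}
The second relation follows from $f(y)\ge f(-y)$ for $y\ge0$. Moreover $w^+\to\infty$ as $\kappa\to0$, and $w^-\to-\infty$ as $\kappa\to\kappa_*$. We have $w^-(0,u)=(1-\eta)e(u)$. For fixed $\kappa>0$ and small $\eta$, we have $w^+(\kappa,u)\le e(u)$.

\begin{corollary}\label{c_push}
Let $C\le K\le cx$ and $x\le|J|$. If $\gamma_K\ge\ell$ at both ends of $J$, then with probability at least $0.9$ the wall $\gamma_1$ exceeds $\ell+c\sqrt{Kx}$ at some time within distance $x$ of the left end.
\end{corollary}

\begin{proof}
By Lemma~\ref{l_updown}(ii), with probability $0.97$ we have $\gamma_K\ge\ell-\lambda\sqrt{Kx}$ at distance $x$ from the left end. Restrict to this shorter window. Let $\ell'$ be the line that agrees with $\ell$ at its left end and with $\ell-\lambda\sqrt{Kx}$ at its right end. We argue along sequences with $K\to\infty$ and $K/x\to0$, and use the profile \eqref{e_profile} relative to $\ell'$, with $T=x/2$.

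Fix a small $\zeta>0$. By Lemma~\ref{l_updown}(ii), with probability $0.97$ the profile is at least $-\lambda'$ for $\kappa\le1$, and at least $-\lambda'\sqrt\zeta$ for $\kappa\le1$ and $|u|=1-\zeta$. Here $\lambda'$ does not depend on $\zeta$. Apply Lemma~\ref{l_comp}(a) to $w^--2\lambda'\sqrt\zeta$ on $[0,\kappa_1]\times[-1+\zeta,1-\zeta]$, with $\kappa_1$ close to $\kappa_*$. For small $\zeta$, it follows that $X_n(0,\cdot)$ exceeds $e/2$ somewhere in any prescribed subinterval of $(-1,1)$. Near $u=-1$ the function $e$ grows like $\sqrt{1+u}$, whereas $\ell-\ell'$ grows linearly. A subinterval close to $-1$ gives the claim.
\end{proof}

\section{Doubling of the curvature and tightness}\label{s_doubling}

Write $\mathcal I=\mathcal I_n(\delta)$. The statement of Theorem~\ref{t_main} is empty along subsequences with $|\mathcal I|=o(n)$. By decreasing $\delta$ we may therefore assume that $\delta$ is small and $|\mathcal I|\ge\delta n$.

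Let $\nu=-m''$. For a closed interval $I$ set
\[
\rho(I)=\nu(I)/|I|,\qquad \kk(I)=\nu(I)^2|I| .
\]
The number $\kk(I)$ compares the concavity $\nu(I)|I|$ of $m$ with the size $\sqrt{|I|}$ of the fluctuations.

\begin{lemma}[Doubling]\label{l_doubling}
We have $\nu(\mathcal I)\ge c$. Moreover there is $K_0$ such that $\nu(I')\ge c\,\nu(I)$ for all adjacent intervals $I,I'\subset\mathcal I$ of equal length with $\kk(I)\ge K_0$.
\end{lemma}

\begin{proof}
We first show that there are constants $\varepsilon,\theta_0,C_1$ with the following property. If $t_1$ is in the interior of $\mathcal I$, $x\le cn$, $\theta\le\theta_0$, and $\theta^2x$ is large, then
\begin{equation}\label{e_step}
\nu[t_1-2x,t_1-x]\ge\theta\quad\Longrightarrow\quad\nu[t_1,t_1+C_1x]\ge\varepsilon\theta .
\end{equation}
Let $\ell_0$ be a tangent of $m$ at $t_1$. Subtract $(\gamma_1-m)(t_1-3x)$ from all heights. This quantity is determined outside all the windows used below. By Lemma~\ref{l_conc}, with probability $0.99$,
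\begin{equation}\label{e_close}
|\gamma_1-m|\le\theta x/16\qquad\text{on }[t_1-3x,t_1+C_1x].
\end{equation}
Put $K=\lfloor c_1\theta^2x\rfloor$ with $c_1$ small.

Consider the line $\ell_0(t)-\frac\theta4(t_1+x-t)+\frac{\theta x}{16}$. Under \eqref{e_close}, $\gamma_1$ is below this line at $t_1-3x$ and at $t_1+x$, and exceeds it by at least $\theta x/8$ at $t_1$. By Lemma~\ref{l_updown}(i), $\gamma_K$ is then unlikely to stay below the line. So with probability $0.9$ there is a time in $[t_1-3x,t_1+x]$ at which $\gamma_K\ge\ell_0-\theta x$. Let $\tau_1$ be the first one.

Let $B$ be large, and set
\[
\varepsilon=1/B,\qquad t_2=t_1+2Bx,\qquad \ell_1(t)=\ell_0(t)-2\theta x-2\varepsilon\theta(t-t_1).
\]
Suppose that $\gamma_K\ge\ell_1$ at some time in $[t_2,n-K]$, and let $\tau_2$ be the last one. Corollary~\ref{c_push} on $[\tau_1,\tau_2]$ shows that, with conditional probability $0.9$, there is a time in $[\tau_1,\tau_1+Bx]$ at which
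\[
\gamma_1\ge\ell_1+c\sqrt{KBx}\ge\ell_0-6\theta x+c\sqrt{KBx}\ge\ell_0+\theta x .
\]
This contradicts \eqref{e_close}. Hence, with probability at least $1/2$, \eqref{e_close} holds and $\gamma_K<\ell_1$ on $[t_2,n-K]$.

By \eqref{e_bc} we have $\gamma_1\le\gamma_K+4K$ at time $n-K$, and $4K\le3\theta x$. So on this event Lemma~\ref{l_updown}(i) applies on $[t_2,n-K]$ to the line $\ell_0(t)+\theta x-2\varepsilon\theta(t-t_2)$. Comparing with \eqref{e_close} at $t_2+z=t_1+C_1x$, we get
\[
m(t_2+z)\le\ell_0(t_2+z)+2\theta x-2\varepsilon\theta z+C\sqrt{Kz}.
\]
For large $C_1$ the right side is at most $\ell_0(t_2+z)-\varepsilon\theta C_1x$. This proves \eqref{e_step}. The same statement holds with time reversed.

Now take $x=\eta|I|$ with $\eta$ small. Some subinterval of $I$ of length $x$ has mass at least $c\,\nu(I)$. An application of \eqref{e_step} produces another interval of length $x$, which carries a fixed fraction of this mass and is displaced by between $x$ and $(C_1+1)x$. After boundedly many applications we are inside $I'$.

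Finally, apply Corollary~\ref{c_push} with $K=\eta n$ to the window $|t|\le n-K$ and the line $-3K$. Together with Lemma~\ref{l_conc} it gives $\max m\ge cn$. For small $\delta$, the slope $m'$ therefore decreases from above $c$ to below $-c$ within $|t|\le(1-\delta)n$. So $\nu(\mathcal I)\ge c$.
\end{proof}

We say that a sequence of intervals $I$ lies \emph{in the bulk} if $|I|=o(n)$ and if its distance from $\R\setminus\mathcal I$ is at least $\varepsilon n$ for some $\varepsilon>0$. If $\kk(I)\ge K_0$, then tripling $I$ multiplies its mass by at least $1+c$. Hence $\nu(I)\to0$ in the bulk.

Let $I=[t_0-T/2,t_0+T/2]$ lie in the bulk, with $\kk(I)\ge K_0$. Let $K\ge1$ be an integer such that $K/\kk(I)$ stays bounded away from $0$ and $\infty$. Then $K/T\to0$. Let $\ell$ be the line of slope $a=m'(t_0)$ that passes through a median of $\gamma_1(t_0)$. Define $X_n$ by \eqref{e_profile}, and put
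\[
M_n(u)=\frac{m(t_0+uT)-m(t_0)-auT}{\sigma(a)\sqrt{KT}} .
\]
By doubling, the concave functions $M_n$ are locally bounded.

\begin{lemma}[Tightness]\label{l_tight}
For each $\kappa\ge0$, the functions $X_n(\kappa,\cdot)$ are tight in $C(\R)$.
\end{lemma}

\begin{proof}
We first consider $X_n-X_n(0,0)$. For $\kappa=0$ this is tight by Lemma~\ref{l_conc}. Let $j=\lceil\kappa K\rceil$ and let $R$ be large. On each of the intervals $t_0\pm[RT,3RT]$, doubling shows that $m$ exceeds its chord by at least $cR\sqrt{KT}$. This is much larger than $\sqrt{jRT}$. By Lemmas~\ref{l_conc} and~\ref{l_updown}(i), with probability tending to $1$ as $R\to\infty$, each of the two intervals contains a time at which $X_n(\kappa,\cdot)-X_n(0,0)\ge-C(R)$. Apply Lemma~\ref{l_updown}(ii) between the first and the last of these times. It shows that $X_n(\kappa,\cdot)-X_n(0,0)$ is bounded in probability on compact sets.

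For $u<u'$ in a compact set, apply Lemma~\ref{l_updown}(ii) to the chord of $\gamma_j$ over a window that starts at $u$. It gives $X_n(\kappa,u')-X_n(\kappa,u)\ge-C\sqrt{u'-u}$ with probability at least $1/2$. A window that ends at $u'$ gives the opposite inequality. By Lemma~\ref{l_conc} the increment is therefore sub-Gaussian on the scale $\sqrt{u'-u}$. Kolmogorov's criterion yields tightness.

It remains to bound $X_n(0,0)$. Let $z_-$ and $z_+$ be the quantiles of $\gamma_1(t_0)$ of order $\varepsilon$ and $1-\varepsilon$. By Lemma~\ref{l_shift},
\[
\P\bigl(\gamma_1(t_0)\ge z_+,\ \gamma_2(t_0)\le z_-\bigr)\ge\varepsilon^2 .
\]
We have just shown that $(\gamma_1-\gamma_2)(t_0)/\sqrt{KT}$ is tight. Hence $z_+-z_-\le C_\varepsilon\sqrt{KT}$.
\end{proof}

\begin{lemma}[Brownian limit]\label{l_brownian}
Suppose that $\kk(I)$ stays bounded, and take $K=1$. Let $(L,M)$ be a subsequential limit of $((X_n(j,\cdot))_{j\ge1},M_n)$. Then $L$ has the Brownian Gibbs property. The increments of $L_1-M$ over intervals of length $x$ are centered and sub-Gaussian on the scale $C\sqrt x$.
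\end{lemma}

\begin{proof}
The second claim follows from Lemma~\ref{l_conc} and \eqref{e_mean}.

Fix $k$ and a compact interval. Outside this window, raise wall $j\le k$ by $(k+1-j)\varepsilon\sqrt T$. By monotonicity and (W1), this moves the conditional law by at most $k\varepsilon\sqrt T$ in the supremum norm. By (W3), the new law is that of independent free bridges, reweighted by a factor in $[0,1]$. The factor vanishes unless the paths are ordered, and it equals $1$ if all gaps are at least $r_0$. The endpoints are now strictly ordered in the limit. So the new law converges to that of Brownian bridges conditioned to be ordered and to stay above $L_{k+1}$.

For such Brownian ensembles the gaps at an interior time are unlikely to be small. Indeed, adding a tent function of height $z\in[0,1]$ to the top $j$ lines preserves the constraints. It changes the density by a bounded factor, as long as the values at the ends and at the tip are bounded. So the probability that these values are bounded and that the $j$-th gap is less than $\eta$ is $O(\eta)$, uniformly in $\varepsilon$. Letting $\varepsilon\to0$, we see that $L$ is almost surely strictly ordered at each fixed time. This applies in particular to the ends of the window. Hence the conditioned bridges converge as $\varepsilon\to0$ to those with the original endpoints, which is the Brownian Gibbs property.
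\end{proof}

\section{Two Harnack inequalities}\label{s_harnack}

Doubling loses a constant factor each time an interval is halved. The next two lemmas lose only one constant factor over arbitrarily many scales.

\begin{lemma}[Large scales]\label{l_H1}
There is $c>0$ with the following property. For every fixed $R$, if $I$ lies in the bulk and $\kk(I)\to\infty$, then for large $n$ all intervals $J\subset I$ with $|J|=|I|/R$ satisfy $\rho(J)\ge c\,\rho(I)$.
\end{lemma}

\begin{proof}
Take $K=\lfloor c_1\kk(I)\rfloor$ in Lemma~\ref{l_tight}. Pass to a subsequence along which $M_n\to M$, and along which the $X_n(\kappa,\cdot)$ converge jointly in law to $X(\kappa,\cdot)$ for rational $\kappa\ge0$. We have $X(0,\cdot)-X(0,0)=M$ by Lemma~\ref{l_conc}. The measure $-M''$ is doubling on all scales, so $M$ is $C^1$. If $c_1$ is small, then for every $|u_0|\le1$ the function $M$ lies at least $10$ below its tangent at $u_0$ at the two points $u_0\pm\frac12$. It suffices to show that $-M''\ge1$ near each such $u_0$.

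\emph{Step 1: a maximum principle.} Define
\[
X^*(\kappa,u)=\inf_{\kappa'<\kappa}X(\kappa',u),\qquad X_*(\kappa,u)=\sup_{\kappa'>\kappa}X(\kappa',u),
\]
with $X^*(0,\cdot)=X(0,\cdot)$. These functions are upper and lower semicontinuous, respectively, and $X_*(\kappa',u)\ge X^*(\kappa,u)$ for $\kappa'<\kappa$. We claim that almost surely, for all $C^2$ functions $w$ with $w_\kappa<0$:
\begin{itemize}
\item $X_*-w$ has no local minimum at a point with $\kappa\ge0$ and $\cN[w]<0$;
\item $X^*-w$ has no local maximum at a point with $\kappa>0$ and $\cN[w]>0$.
\end{itemize}
Suppose that there is such an extremum at $(\kappa_0,u_1)$. Add a quartic term to $w$ to make it strict on a small box, and add a constant so that its value is zero. If $\kappa_0>0$, we extend $w$ from the box up to $\kappa=0$ as follows. For a maximum, add a steep decreasing function of $\kappa$ that vanishes near $\kappa_0$. For a minimum, use $w(\psi(\kappa),u)$, where $\psi'>0$, $\psi(\kappa)\ge\kappa$, $\psi$ is the identity near $\kappa_0$, and $\psi$ takes its values in the box. By monotonicity of $X$ in $\kappa$, the extremum is then strict on the whole extended rectangle.

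Now shift $w$ slightly, so that it crosses $X$ only near the extremum. Then a whole neighborhood of $X$ lies in the event (a) or (b) of Lemma~\ref{l_comp}, and so has probability zero. The claim follows by separability.

\emph{Step 2: a forbidden sign pattern.} Adding an affine function of $u$ does not change $\cN$. So we may assume that $u_0=0$, $M(0)=M'(0)=0$ and $X(0,\cdot)=M$. Let $l(u)$ be affine, with $|l|\le2$ on $[-\frac12,\frac12]$. We claim that $M-e-l$ cannot have the signs $+,-,+$ at points $u_1<u_2<u_3$ of this interval. Suppose that it does.

The function $M-e-l$ is negative at $-\frac12$ and at $u_2$. If $X(\kappa,\cdot)\le e+l$ on $[-\frac12,u_2]$ for all $\kappa>0$, then Lemma~\ref{l_updown}(i), applied with $\kappa\to0$ to lines just above the tangent of $e+l$ at $u_1$, gives $M(u_1)\le(e+l)(u_1)$. This is false. The same argument applies on the right. Hence there are a rational $\kappa_0>0$ and points $u_1'<u_2<u_3'$ with $X(\kappa_0,u_i')>(e+l)(u_i')$.

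Choose the parameter $\eta$ of the barriers small, and then $\varepsilon>0$ small. In the rectangle $[0,\kappa_*]\times[-\frac12,\frac12]$, consider the compact sets
\[
P=\{X^*\ge w^++l+\varepsilon\},\qquad P'=\{X_*\le w^-+l-\varepsilon\}.
\]
Then $(\kappa_0,u_i')\in P$ and $(0,u_2)\in P'$. The set $P$ avoids the top, because $w^+$ is infinite there. It avoids the sides, because $M\le-10$ there. The set $P'$ avoids the bottom.

The component of $(\kappa_0,u_i')$ in $P$ must reach the bottom. Otherwise it lies in a relatively open and closed part of $P$ which avoids the bottom, and the maximum of $X^*-w^+-l$ over that part contradicts Step~1 and \eqref{e_barriers}. In the same way, the component of $(0,u_2)$ in $P'$ must reach one of the sides.

Move the two components of $P$ slightly towards the top. By monotonicity in $\kappa$ and by $w^+\ge w^-$, we have $X_*>w^-+l$ on the moved sets. The same inequality holds on the vertical segments that join them to the top at $u_1'$ and $u_3'$, because $w^-\le e$. These sets separate $(0,u_2)$ from both sides in the part of the rectangle that contains $P'$. This is a contradiction.

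\emph{Step 3.} The chords $l$ of $M-e$ over short intervals near $0$ are close to the constant $-1$. If $M-e$ were strictly below such a chord at an intermediate point, then lowering the chord slightly would give the forbidden pattern. So $M-e$ is concave near $0$, and $-M''\ge-e''\ge1$ there.
\end{proof}

\begin{corollary}\label{c_exponent}
Fix $\varepsilon>0$. If $J$ lies in the bulk and $|J|\ge n^{2/3+\varepsilon}$, then $\kk(J)\ge n^{\varepsilon}$ for large $n$.
\end{corollary}

\begin{proof}
Fix a large $R$. By Lemma~\ref{l_H1} there are $\eta>0$ and $K_R$ such that its conclusion holds whenever $|I|\le\eta n$ and $\kk(I)\ge K_R$. By Lemma~\ref{l_doubling}, intervals of length comparable to $\eta n$ have $\rho\ge c_{\eta,R}/n$. Descend to $J$ in steps of ratio $R$. As long as $\kk\ge K_R$, we have
\[
\rho\ge c_{\eta,R}\,n^{-1}c^{\log n/\log R}\ge n^{-1-\varepsilon}.
\]
Then $\kk=\rho^2|I|^3\ge n^\varepsilon$, so the descent does not stop before $J$.
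\end{proof}

\begin{lemma}[The scale of the fluctuations]\label{l_H2}
There are $c>0$ and $K_1\ge K_0$ with the following property. Let $I$ lie in the bulk, with $\kk(I)$ bounded. Then for large $n$, all intervals $J\subset I$ with $\rho(I)^2|J|^3\ge K_1$ satisfy $\rho(J)\ge c\,\rho(I)$. The constants do not depend on the bound for $\kk(I)$.
\end{lemma}

\begin{proof}
Suppose that $\rho(J)<c\rho(I)$ along a subsequence, and pass to a limit $(L,M)$ as in Lemma~\ref{l_brownian}. After a translation, $J$ becomes $[-x,x]$, while $I$ has length $1$. Let $k$ be the limit of $\kk(I)$, so that $kx^3\ge K_1/8$. Subtract a linear function so that $M(-x)=M(x)$. By assumption and by doubling,
\[
M(0)-M(\pm x)\le Cc\sqrt k\,x^2,\qquad M(0)-M(\pm\tfrac12)\ge c_2\sqrt k,
\]
where $c_2$ does not depend on $c$.

Let $K=\lfloor c_1k\rfloor$ with $c_1$ small. Let $B_1>\dots>B_K$ be non-intersecting Brownian bridges on $[-1,1]$ from $0$ to $0$, independent of $L$. At a fixed time they are distributed like the eigenvalues of a GUE matrix. Hence \cite{TW}
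\[
B_1(u)=\sqrt{2K}\,e(u)+O(K^{-1/6})
\]
in probability, uniformly for $|u|\le\frac12$.

For $z\in\R$ consider $D_j=L_j-B_j-z$ on $[-\frac12,\frac12]$. Give $z$ the Lebesgue measure, and let $\mu$ be its product with $\P$. Put
\[
H=\sqrt{2K}\,(1-e(x))-\bigl(M(0)-M(x)\bigr).
\]
If $c$ is small compared with $\sqrt{c_1}$, then $H$ is of order $\sqrt K x^2$. If $K_1$ is then taken large, $H$ is much larger than $\sqrt x$ and $K^{-1/6}$. So the event
\[
\mathcal C=\bigl\{|D_1(\pm x)-D_1(0)-H|\le H/20\bigr\},
\]
which does not depend on $z$, has probability as close to $1$ as we wish.

Let $E$ be the event that $D_j(\pm\frac12)<0$ for all $j\le K$, and that $|D_1|$ is within $H/10$ of $H/2$ at the three times $-x,0,x$. Let $E^+\subset E$ be the event that, in addition, the signs of $D_1$ at these times are $+,-,+$. Given $L$ and $B$, choose $z$ with $|D_1(0)+H/2|\le H/20$. For small $c_1$ the condition at $\pm\frac12$ then holds with high probability. Hence $\mu(E^+)\ge H/20$. On the other hand, $E\setminus E^+$ is disjoint from $\mathcal C$, so $\mu(E\setminus E^+)\le H\,\P(\mathcal C^c)$. We get a contradiction once we show that
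\begin{equation}\label{e_swap}
\mu(E^+)\le\mu(E\setminus E^+).
\end{equation}

Condition on $z$, on $L_{K+1}$, on all values at $\pm\frac12$, and on the unordered pairs $\{L_j(u),B_j(u)+z\}$. This determines $E$. For independent bridges, the excursions of the $D_j$ from zero that avoid the times $\pm\frac12$ would have independent fair signs. By the Brownian Gibbs property, we have to condition these signs on the two order constraints.

Call an excursion of $D_j$ and an excursion of $D_{j+1}$ \emph{linked} if, at some common time, the smaller value of pair $j$ is at most the larger value of pair $j+1$. The constraints say exactly two things. Linked excursions have the same sign. An excursion of $D_K$ is positive if the smaller value of pair $K$ is at most $L_{K+1}$ at some time during it. Thus a cluster of linked excursions has a fair sign, unless it is positive and reaches the index $K$, or it is negative and reaches one of the times $\pm\frac12$.

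On $E^+$, consider the clusters of $(1,-x)$, $(1,0)$ and $(1,x)$. Draw them in $[1,K]\times[-\frac12,\frac12]$, with links as vertical segments. Clusters of opposite signs are disjoint. If both outer clusters reach the index $K$, then the middle one cannot reach a side. So at least one of the three clusters has a fair sign. The conditional probability of $E^+$ is therefore at most $1/2$, which proves \eqref{e_swap}.
\end{proof}

\section{Proof of edge universality}\label{s_proof}

\begin{proof}[Proof of Theorem~\ref{t_main}]
\emph{Step 1: the local scale.} Remove an interval of length $\varepsilon n$ at each end of $\mathcal I$. Bisect the rest repeatedly, and stop at an interval $I$ as soon as $\kk(I)\le k_n$. Here $k_n\to\infty$ so slowly that Lemma~\ref{l_H2} still applies to all stopped intervals, and that $k_n\le\log n$. By doubling, $\kk(I)$ is comparable to $k_n$.

Let $t$ be a uniform point of the remaining part of $\mathcal I$, and let $I$ be its stopped interval. Put
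\[
T=K_1^{1/3}\rho(I)^{-2/3}.
\]
Then $|I|/T\to\infty$. Corollary~\ref{c_exponent} gives $T\le n^{2/3+o(1)}$. Since $\nu(\mathcal I)\le2$, the mean of $\rho(I)$ is $O(1/n)$. So $T\ge n^{2/3-o(1)}$ with probability tending to $1$.

\emph{Step 2: the parabola.} Consider the measure
\[
\nu_t(A)=\sqrt T\,\nu(t+TA),\qquad A\subset\R,
\]
which is random through $t$. Given $I$, the point $t$ is uniform in $I$. So the mean of $\nu_t[u,u+1]$, restricted to the event that the corresponding interval lies in $I$, is at most $\sqrt{K_1}$. On this event Lemma~\ref{l_H2} gives $\nu_t[u,u+1]\ge c\sqrt{K_1}$.

Since $|I|/T\to\infty$, the measures $\nu_t$ are tight. Every subsequential limit is a stationary random measure on $\R$, with finite intensity and with mass at least $c\sqrt{K_1}$ in each closed unit interval. By the ergodic theorem, its averages over $[0,u]$ and over $[-u,0]$ converge almost surely to a common limit in $(0,\infty)$.

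Pass to a subsequence and use a Skorokhod representation for $\nu_t$ and $m'(t)$. For almost every realization we obtain a deterministic sequence $t_n$ along which the functions $M_n$, formed with $K=1$ and the scale $T$, converge to a function $M$ with
\begin{equation}\label{e_parabola}
M(u)/u^2\longrightarrow-b\quad\text{as }|u|\to\infty,\qquad 0<b<\infty .
\end{equation}

\emph{Step 3: identification of the limit.} Fix such a sequence. Lemmas~\ref{l_tight} and~\ref{l_brownian} apply with a constant multiple of $T$, and hence with any constant multiple. We choose the multiple for which $b=2^{-1/2}$. Let $L$ be a subsequential limit of the walls. By Lemma~\ref{l_brownian}, $L_1(u)=M(u)+O(1+\sqrt{|u|})$ in probability. So \eqref{e_parabola} and Theorem~\ref{t_AH} give
\[
L_j(u)=\cS_j(u)+\mathfrak lu+\mathfrak c .
\]
The same estimate on $L_1$ shows that $\mathfrak l$ is constant and that it is determined by $M$.

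We show that $\mathfrak c$ is constant too. The process $\mathcal A_1$ is ergodic \cite{PS}, so $\mathfrak c$ is a function of $L_1$. Lemma~\ref{l_shift} passes to the limit in the form
\[
\E\bigl[F(L_1)\,\psi(L_{j+1}(0))\bigr]\le\E[F(L_1)]\ \E[\psi(L_j(0))],
\]
for bounded $F\ge0$ and bounded continuous increasing $\psi$. This holds first for continuous $F$, and then for measurable $F$ by approximation. By \cite{Sos}, we have $\mathcal A_j(0)+(3\pi j/2)^{2/3}\to0$ in probability. Consecutive centerings differ by $o(1)$. Shifting $\psi$ accordingly and letting $j\to\infty$, we obtain
\[
\E[F(L_1)\psi(\mathfrak c)]\le\E[F(L_1)]\,\E[\psi(\mathfrak c)].
\]
The choice $F(L_1)=\psi(\mathfrak c)$ with $\psi\ge0$ shows that $\psi(\mathfrak c)$ has variance zero. So $\mathfrak c$ is constant, and the centering at the median determines its value. Hence the limit $L$ is unique. We absorb $\mathfrak c$ into $b_n$ and $\mathfrak l$ into $a_n$. This changes the slope by $O(T^{-1/2})$.

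\emph{Step 4: the exceptional set.} Choose $\varepsilon_n\to0$ slowly. For each $t$, take the infimum of the Prokhorov distance between the rescaled walls at $t$ and $\cS$, over all $b_n$, all $a_n$ within $\varepsilon_n$ of $m'(t)$, and all $T_n\in[n^{2/3-\varepsilon_n},n^{2/3+\varepsilon_n}]$. We have shown that every subsequence has a further subsequence along which this infimum tends to zero in probability, for uniform $t$. So it tends to zero in probability along the full sequence. Since $\varepsilon$ in Step~1 was arbitrary, it tends to zero uniformly outside a set of $o(n)$ times. The remaining times form $\mathcal G_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_tree}]
Combine Theorem~\ref{t_main} with Lemmas~\ref{l_tree} and~\ref{l_corner}, and recall that $\mathcal A_1(0)$ has the GUE Tracy--Widom law.
\end{proof}

\begin{remark}
We expect that there are no exceptional times and that $T_n/n^{2/3}$ converges when $t_n/n$ does. Our argument gives neither statement. It also does not give a formula for the arctic curve when $d\ge3$.
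\end{remark}

\end{document}
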